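\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\CZ}{\operatorname{CZ}}

\begin{document}

\title[A symplectic Torelli theorem for Milnor fibers]{Minkowski decompositions and a symplectic Torelli theorem for Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smoothing components of an isolated toric Gorenstein threefold singularity are indexed by Minkowski decompositions of a lattice polygon. We classify the simply connected Milnor fibers of these singularities. Their diffeomorphism type depends only on their Betti numbers, while their symplectomorphism type determines both the singularity and the decomposition. In particular, one singularity can have arbitrarily many Milnor fibers which are diffeomorphic and pairwise non-symplectomorphic.
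\end{abstract}

\maketitle

\section{Introduction}

Fix a lattice $N$ of rank two and a lattice polygon $P \subset N_\R$ whose edges have lattice length one. The cone over $P$ defines an isolated toric Gorenstein threefold singularity $X_P$, and every such singularity arises in this way. By Altmann \cite{Alt97}, the smoothing components of $X_P$ correspond to the ways of writing
$$ P = R_1 + \ldots + R_q $$
as a Minkowski sum of primitive segments and unimodular triangles. We simply call these \emph{decompositions}. Each decomposition $\cD$ has a Milnor fiber $W_\cD$, which is a Stein filling of the link of $X_P$. We denote its symplectic completion by $\widehat W_\cD$.

A basic problem about smoothings is \emph{whether the Milnor fiber determines the smoothing component}. For toric surface singularities the oriented diffeomorphism type does so, up to symmetries of the singularity, by the work of Lisca \cite{Lisca} and N\'emethi--Popescu-Pampu \cite{NPP}. Isolated toric Gorenstein singularities of dimension at least four are rigid \cite{Alt95}. This paper settles the problem in the remaining dimension, three.

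Here the smooth topology remembers very little. The Milnor fiber is simply connected exactly when the edge vectors of $P$ generate $N$, and then we have:

\begin{thm}[see Theorem \ref{thm:smooth}] \label{intro:smooth}
If $\cD$ consists of $a$ segments and $b$ triangles and $W_\cD$ is simply connected, then $W_\cD$ is diffeomorphic to the boundary connected sum of $a+2b-2$ copies of $S^2 \times D^4$ and $a+b-1$ copies of $S^3 \times D^3$.
\end{thm}

In contrast, \emph{the symplectic structure remembers everything}. Call two decompositions, possibly of different polygons, \emph{equivalent} if a lattice isomorphism carries the summands of one to those of the other, up to translation and reordering.

\begin{thm}[see Theorem \ref{thm:torelli}] \label{intro:torelli}
Suppose $W_\cD$ and $W_{\cD'}$ are simply connected. Then $\widehat W_\cD$ and $\widehat W_{\cD'}$ are symplectomorphic if and only if $\cD$ and $\cD'$ are equivalent.
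\end{thm}

No condition at infinity is imposed on the symplectomorphism. A singularity with more than one smoothing component always has simply connected Milnor fibers, so the following needs no such hypothesis.

\begin{cor} \label{intro:cor}
\begin{enumerate}
\item Two smoothing components of $X_P$ have symplectomorphic completed Milnor fibers if and only if an affine lattice automorphism of $P$ carries one to the other.
\item For every $k \geq 1$ there is a polygon $P$ with $12k$ edges such that $X_P$ has at least $\frac{1}{12}\binom{2k}{k}$ Milnor fibers which are diffeomorphic, with homotopic almost complex structures, and whose completions are pairwise non-symplectomorphic.
\end{enumerate}
\end{cor}

We know of no earlier example of an isolated singularity of dimension at least three with two Milnor fibers as in (2).

To prove Theorem \ref{intro:torelli} we extract an algebraic variety from symplectic cohomology. Let $N_i \subset N$ be the lattice spanned by the edges of $R_i$ and put $\Lambda = \bigoplus_i N_i$. Then $H_2(W_\cD)$ is the kernel of the summation map $\Lambda \to N$. Translate $R_i$ so that $0$ is a vertex, and let $f_i \in \C[N_i] \subset \C[\Lambda]$ be the sum of the monomials at its vertices. The singular locus of the hypersurface $f_1 \cdots f_q = 0$ is the reduced variety
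$$ S = \bigcup_{i<j} \{f_i = f_j = 0\} \subset \Spec \C[\Lambda]. $$

\begin{thm}[see Theorem \ref{thm:algebra}] \label{intro:algebra}
Let $W = W_\cD$ be simply connected. Take symplectic cohomology with coefficients in $R = \C[H_2(W)]$, and let $K$ be the fraction field of $R$. As $R$-algebras,
$$ SH^0(W) \big/ \operatorname{Ann}\big(SH^3(W) \otimes_R K\big) \cong \cO(S). $$
\end{thm}

The proof compares two counts. Holomorphic discs bounded by a single monotone torus give a lower bound for the rank of $SH^3$, namely a sum of mixed areas. Reeb orbits on the link give an upper bound in terms of interior lattice points of $P$. The two bounds agree by Pick's formula. Homological mirror symmetry is not used.

Let us mention the related works. The torus we use is a fiber of a Lagrangian fibration of the kind constructed by Gross \cite{Gross}. The open Gromov--Witten invariants of such fibers, and the factorization of the disc potential along a Minkowski decomposition, are due to Lau \cite{Lau}; see also Auroux \cite{Auroux}. We rederive that count because we need the signs and the discs themselves. The indices of toric Reeb orbits were computed by Abreu--Macarini \cite{AM}, and related to lattice points by Abreu--Macarini--Moreira \cite{AMM}. McLean \cite{McLean} used the ring structure of symplectic cohomology to distinguish Stein manifolds, and the idea that a torus action provides functions on the mirror appears in \cite{Teleman,Ritter16,LS}. Smith--Wemyss \cite{SW} studied Fukaya categories of some threefolds of the type considered here, with three singular fibers.

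Exotic Stein fillings of links of surface singularities were constructed by Akhmedov--Ozbagci \cite{AO}, and Stein fillings are compared with Milnor fibers in \cite{PS,BNP}. In higher dimensions, Oba \cite{Oba} found contact manifolds with infinitely many Stein fillings, distinguished by their homotopy types. For two segments $\widehat W_\cD$ is the cotangent bundle of a lens space, a case treated by Abouzaid--Kragh \cite{AK}. We do not compare non-simply connected Milnor fibers of different singularities in this paper.

\section{Milnor fibers from Minkowski decompositions} \label{sec:fibers}

We assume that $X_P$ is singular, so that $q \geq 2$. Let $k_i = \dim R_i$, and let $u_{i0} = 0, u_{i1}, \ldots, u_{ik_i}$ be the vertices of $R_i$. Since the edges of $P$ have length one, no two segments among the $R_i$ are parallel, and $P$ has $m = 2a+3b$ edges. Write $\pi: \Lambda \to N$ for the summation map and $H = \ker \pi$. Put $T = N \otimes S^1$ and $T_\C = N \otimes \C^\times$.

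Let $\cX$ be the affine toric variety of the cone in $(N \oplus \Z^q)_\R$ spanned by the polytopes $R_i \times \{\epsilon_i\}$, where $\epsilon_1, \ldots, \epsilon_q$ is the standard basis. The dual basis gives functions $t_1, \ldots, t_q$, which generate the ring of $T_\C$-invariants. Altmann's family \cite{Alt97} consists of the threefolds
$$ X_c = \{t_1 + c_1 = \ldots = t_q + c_q\} \subset \cX, \qquad c \in \C^q, $$
with $X_0 = X_P$. We take the $c_i$ to be distinct and denote the common value by $t: X_c \to \C$.

Away from the $c_i$, each fiber of $t$ is one free $T_\C$-orbit. Over the complement of $\{c_j : j \neq i\}$ the map $t$ is modelled on the toric variety of the cone over $R_i$, that is, on
\begin{equation} \label{eq:local}
\C^{k_i+1} \times (\C^\times)^{2-k_i} \to \C, \qquad t = c_i + x_0 \cdots x_{k_i}.
\end{equation}
The fiber over $c_i$ has components $E_{il} = \{x_l = 0\}$, one for each vertex $u_{il}$.

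Let $\lambda = (l_1, \ldots, l_q)$ be a choice of a vertex in each summand. The cocharacters $(u_{il_i}, \epsilon_i)$ define a toric morphism $T_\C \times \C^q \to \cX$, which is an open embedding where at most one $t_i$ vanishes. It restricts to an equivariant open embedding over $\C$,
\begin{equation} \label{eq:chart}
\phi_\lambda : T_\C \times \C \to X_c,
\end{equation}
whose image meets the fiber over $c_i$ in the open orbit of $E_{il_i}$. Two such charts differ by multiplication by a $T_\C$-valued function of $t$. Hence $d\log g_1 \wedge d\log g_2 \wedge dt$, where $g_1, g_2$ are coordinates on $T_\C$, is independent of the chart. The charts cover $X_c$ outside codimension two, so this is a $T$-invariant holomorphic volume form $\Omega$ on $X_c$.

Embed $\cX$ in an affine space by non-constant monomials, and let $\psi$ be the squared norm. A multiple of the sum of the barycenters of the $R_i \times \{\epsilon_i\}$ defines a $\C^\times$-action with positive weights, for which all $t_i$ have the same weight. Thus all spheres centered at the origin are transverse to $X_0$, and for small $c$ the Milnor fiber is
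$$ W = W_\cD = X_c \cap \{\psi \leq 1\}. $$
It has the $T$-invariant Liouville form $\theta = -d^c \psi$. Up to symplectomorphism $\widehat W$ does not depend on the choices. Let $\mu$ be the moment map obtained by contracting $\theta$ with the vector fields of $T$. Fix a small $\rho > 0$, take $|c_i| \ll \rho$, and put
$$ D = \{|t| \leq \rho\} \subset \C, \qquad L = \mu^{-1}(0) \cap t^{-1}(\partial D) \subset X_c. $$
Join $\rho$ to the points $c_i$ by embedded arcs in $D$ which meet only at $\rho$. Let $C_i$ be the part of $\mu^{-1}(0)$ over the $i$-th arc and $O$ the part over $\rho$. Put $T_i = N_i \otimes S^1$.

\begin{lemma} \label{lem:retract}
$L$ is a principal $T$-bundle over $\partial D$ contained in $\{\psi < 1/2\}$. Each $C_i$ is the mapping cylinder of $O \cong T \to T/T_i$, and the inclusion $\bigcup_i C_i \subset W$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
We use Kempf--Ness theory \cite{Neeman,Schwarz}. The zero set of the moment map meets each fiber of $\cX \to \C^q$ in a single $T$-orbit. This orbit lies in the closed $T_\C$-orbit, and it is where $\psi$ is minimal on the fiber. There is a $T$-equivariant deformation retraction onto the zero set which preserves the fibers and does not increase $\psi$.

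The minimum $\psi_0(t_1, \ldots, t_q)$ of $\psi$ on a fiber is continuous and proper. It is smooth on $(\C^\times)^q$, since $\psi$ is strictly convex in logarithmic coordinates on a free orbit. The $\C^\times$-action shows that $\psi_0(t, \ldots, t)$ is a function of $|t|$ which vanishes at $0$ and has positive derivative elsewhere. So for small $\rho$ and $c$, the set
$$ D' = \{t : \psi_0(t-c_1, \ldots, t-c_q) \leq 1\} $$
is a closed disc, and this function of $t$ is less than $1/2$ on $D$. Thus $W$ deformation retracts onto the part of $\mu^{-1}(0)$ over $D'$.

Applying the retraction to a section from \eqref{eq:chart} gives a continuous section of $\mu^{-1}(0) \to \C$. By \eqref{eq:local} the closed orbit over $c_i$ has stabilizer $T_i$ in $T$. Hence $\mu^{-1}(0)$ is obtained from $T \times \C$ by dividing $T \times \{c_i\}$ by $T_i$ for each $i$. A deformation retraction of $D'$ onto the union of the arcs lifts to this quotient.
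\end{proof}

\begin{lemma} \label{lem:homology}
We have $\pi_1(W) = N/\pi(\Lambda)$, $H_2(W) = H$, $H_3(W) \cong \Z^{q-1}$ and $H_k(W) = 0$ for $k > 3$. Moreover
$$ H_2(W,O) = \Lambda, \qquad H_3(W,O) = \textstyle\bigoplus_{i=1}^q \bigwedge^2 N. $$
Up to an overall sign, the map $H_1(T) \otimes H_2(W,O) \to H_3(W,O)$ induced by the action sends $\xi \otimes (e_1, \ldots, e_q)$ to $(\xi \wedge e_1, \ldots, \xi \wedge e_q)$.
\end{lemma}

\begin{proof}
The fundamental group is given by van Kampen's theorem. We have $H_k(W,O) = \bigoplus_i H_k(C_i,O)$. Since $T \to T/T_i$ has a section, the boundary map identifies $H_k(C_i,O)$ with the kernel of $H_{k-1}(T) \to H_{k-1}(T/T_i)$. This kernel is $N_i$ for $k = 2$, is $\bigwedge^2 N$ for $k = 3$, and is zero otherwise. The boundary map commutes with the action up to sign. The absolute groups follow from the exact sequence of $(W,O)$.
\end{proof}

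From now on we assume that $\pi$ is surjective, so that $W$ is simply connected.

\begin{thm} \label{thm:smooth}
$W$ is diffeomorphic to
$$ \natural^{a+2b-2} (S^2 \times D^4) \ \natural\ \natural^{a+b-1} (S^3 \times D^3). $$
Two Milnor fibers with the same $(a,b)$ are related by a diffeomorphism preserving the homotopy class of the almost complex structure.
\end{thm}

\begin{proof}
The link $Y = \partial W$ has fundamental group $N/\pi(\Lambda) = 0$ and second Betti number $m-3$ \cite{Lerman}. By Lemma \ref{lem:homology},
$$ b_2(W) + b_3(W) = (a+2b-2) + (a+b-1) = m-3. $$
Comparing ranks in the exact sequence
$$ H_3(W) \to H_3(W,Y) \to H_2(Y) \to H_2(W) \to 0 $$
shows that the intersection form on $H_3(W)$ vanishes.

Since $W$ is simply connected, bases of $H_2(W)$ and $H_3(W)$ are represented by spheres. By general position and the Whitney trick we can make them embedded and disjoint. Their normal bundles are trivial, since $c_1(W) = 0$ and $\pi_2(SO(3)) = 0$. Let $V$ be a boundary connected sum of their tubular neighborhoods in the interior of $W$. The inclusion $V \subset W$ is a homology isomorphism. Its complement is simply connected, because $V$ is a regular neighborhood of a complex of codimension three, and both $\partial V$ and $Y$ are simply connected. The h-cobordism theorem gives $W \cong V$.

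As $V$ has an orientation-reversing diffeomorphism, we may match orientations. Almost complex structures are then sections of a bundle with fiber $SO(6)/U(3) = \mathbb{CP}^3$ over a space homotopy equivalent to a $3$-complex. The only obstruction to a homotopy lies in $H^2(W;\Z)$, and twice this class is the difference of the first Chern classes. It vanishes since $H^2(W;\Z)$ is torsion-free.
\end{proof}

\section{A monotone torus and its holomorphic discs} \label{sec:discs}

The torus $L$ is a one-parameter family of orbits in $\mu^{-1}(0)$, so it is Lagrangian. We frame it by the vector fields of $T$ and an invariant lift of the rotation field of $\partial D$. The lifts form a convex set, so this fixes an orientation and a spin structure. The value of $\Omega$ on the frame is a constant multiple of $t$. Hence the Maslov index of a disc is twice the winding number of $t$ along its boundary. Since $\theta$ vanishes on the orbits in $L$, the area is also proportional to this winding number. The constant is positive because of the holomorphic discs found below. Thus $L$ is monotone.

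Put $e_\lambda = (u_{1l_1}, \ldots, u_{ql_q}) \in \Lambda$. We map $\Lambda = H_2(W,O)$ to $H_2(W,L)$ by the inclusion. The following is the disc count of \cite{Lau}, in the form that we need.

\begin{prop} \label{prop:discs}
Up to reparametrization, the holomorphic discs of Maslov index two bounded by $L$ form one free $T$-orbit $T \cdot v_\lambda$ for each $\lambda$. They are regular, and the evaluation maps $T \times \partial D \to L$ are diffeomorphisms, all of the same degree. If $\beta_0$ is the class of $v_0 = v_{(0,\ldots,0)}$, then
$$ H_2(W,L) = \Z\beta_0 \oplus \Lambda, \qquad [v_\lambda] = \beta_0 + e_\lambda. $$
\end{prop}

\begin{proof}
Discs in $X_c$ bounded by $L$ stay in $\{\psi < 1/2\}$ by the maximum principle. If $v$ has Maslov index two, then $t \circ v$ has degree one, so we can parametrize $v$ as a section of $t$ over $D$. A section avoids the critical points of $t$. It therefore lies in exactly one chart \eqref{eq:chart}, say $v(t) = \phi_\lambda(g(t),t)$. In this chart $L$ is given by $\log|g| = h_\lambda(t)$ for a smooth map $h_\lambda: \partial D \to N_\R$. Solving the Dirichlet problem gives a holomorphic solution $g: D \to T_\C$, unique up to $T$.

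Division by $g(t)$ identifies the boundary value problem with that of the constant section for $T \times \partial D \subset T_\C \times D$, and it respects the framings. So the discs are regular, and their sign is independent of $\lambda$.

Let $F = T \cdot v_0(D) \cong T \times D$. Then $\partial F = L$, and $O \subset F$ is a homotopy equivalence. The exact sequence of $(W,F,L)$ and the Maslov index give $H_2(W,L) = \Z\beta_0 \oplus \Lambda$.

For $l \geq 1$ the divisor $E_{il}$ misses $F$. In \eqref{eq:local}, the coordinate $x_l$ has weight $\delta_{ll'}$ under the cocharacter $u_{il'}$. Computing intersection numbers as winding numbers of $x_l$, we find that the divisors $E_{il}$ with $l \geq 1$ are dual to the basis $\{u_{il}\}$ of $\Lambda$. Since $v_\lambda \cdot E_{il} = \delta_{l,l_i}$, the class of $v_\lambda$ is as stated.
\end{proof}

We normalize the common degree to be $1$. Write $w^e$ for the monomial of $e \in \Lambda$, set $w^{\beta_0} = 1$, and let $w_{il}$ be the monomial of $u_{il} \in N_i$. Put
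$$ f_i = 1 + \sum_{l=1}^{k_i} w_{il}, \qquad \nu_i = \sum_{l=1}^{k_i} w_{il}\, u_{il} \in \C[\Lambda] \otimes N. $$
The disc potential is $\sum_\lambda w^{e_\lambda} = \prod_i f_i$. In $\C[\Lambda] \otimes H_1(L)$ we have
\begin{equation} \label{eq:gradient}
\sum_\lambda w^{e_\lambda} [\partial v_\lambda] = \Big(\prod_i f_i\Big)\, \partial\beta_0 + \sum_i \nu_i \prod_{j \neq i} f_j,
\end{equation}
and this vanishes on $S$.

We also need a count with an interior constraint. Let $\Gamma$ be a generic $3$-cycle in $(W, \partial W)$ disjoint from $L$. Consider the parametrized holomorphic discs $v$ in the class $[v_\lambda]$ with $v(0) \in \Gamma$. Their boundary values $v(1)$ form a $2$-cycle $\Theta_\lambda(\Gamma)$ in $L$. Define
$$ \Theta(\Gamma) = \sum_\lambda w^{e_\lambda}\, [\Theta_\lambda(\Gamma)] \in \C[\Lambda] \otimes H_2(L). $$
Let $S_{ij} = \{f_i = f_j = 0\}$, and identify $\bigwedge^2 N$ with $\Z$.

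\begin{prop} \label{prop:sweep}
For each $i$ there is a cycle $\Gamma_i$ as above with
\begin{equation} \label{eq:sweep}
\Theta(\Gamma_i) \cdot \partial\beta_0 = \pm \sum_{j \neq i} (\nu_j \wedge \nu_i) \prod_{k \neq i,j} f_k.
\end{equation}
For every $j \neq i$, this function is not identically zero on $S_{ij}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:homology}, the projection of $H_3(W,F) = H_3(W,O)$ onto its $i$-th summand defines a class $h_i \in H^3(W,F)$. By duality it is represented by a cycle $\Gamma_i$ in $(W \setminus F, \partial W)$.

The discs $g \cdot v_\lambda$ with a boundary marked point on the loop $\partial v_0$ are given by the pairs $(g,\tau) \in T \times \partial D$ with $g \cdot v_\lambda(\tau) = v_0(\tau)$. These form a circle parametrized by $\tau$, along which $g$ traces a loop of class $-\pi(e_\lambda)$. The number $\Theta_\lambda(\Gamma_i) \cdot \partial\beta_0$ is the value of $h_i$ on the $3$-chain swept out by this circle of discs. By Lemma \ref{lem:homology} it equals $\pm\, \pi(e_\lambda) \wedge u_{il_i}$. The sign does not depend on $\lambda$, by Proposition \ref{prop:discs}. Now \eqref{eq:sweep} follows by expanding
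$$ \sum_\lambda w^{e_\lambda} \sum_{j \neq i} u_{jl_j} \wedge u_{il_i}. $$

On $S_{ij}$ only the $j$-th term of \eqref{eq:sweep} survives. Its factors $f_k$ involve independent variables and are not identically zero. If $R_i$ and $R_j$ are segments, then $\nu_j \wedge \nu_i = u_{j1} \wedge u_{i1} \neq 0$. Otherwise one of them, say $R_i$, is a triangle. Then $\nu_i$ ranges over a dense subset of an affine line not containing $0$, independently of the nonzero vector $\nu_j$. So $\nu_j \wedge \nu_i$ is generically nonzero.
\end{proof}

\section{Symplectic cohomology of the Milnor fibers} \label{sec:SH}

Let $R = \C[H]$, with fraction field $K$. Since $H = \pi_2(W)$, the Floer complex generated by orbits together with homotopy classes of capping discs is a free $R$-module. We write $SH^*(W)$ for the resulting symplectic cohomology. It has a canonical $\Z$-grading, because $c_1(W) = 0$ and $H^1(W) = 0$.

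We use the following standard results. Some of the references work over a Novikov field. Recording the homotopy class of each curve changes none of the moduli spaces, and all sums are finite since $W$ is exact and $L$ is monotone.

\begin{enumerate}
\item[(F1)] $SH^*(W)$ is a graded commutative unital $R$-algebra. An exact symplectomorphism between completions induces an isomorphism of graded algebras, compatible with the induced map on $H_2$ \cite{Seidel08,McLean,Ritter13}.

\item[(F2)] There is an exact sequence $H^k(W;R) \to SH^k(W) \to SH^k_+(W)$. For any nondegenerate contact form on $\partial W$, the group $SH^*_+(W)$ is a direct limit of cohomologies of free complexes. Their generators come in pairs, of degrees $3 - \CZ(\gamma)$ and $2 - \CZ(\gamma)$, indexed by the closed Reeb orbits $\gamma$ of bounded period \cite{Seidel08,Ritter13}.

\item[(F3)] For a commutative $\C[H_2(W,L)]$-algebra $A$, the pearl complex defines a $\Z/2$-graded unital $A$-algebra $QH(L;A)$. Counting Floer half-cylinders with boundary on $L$ defines a unital $R$-algebra homomorphism $\CO$ from $SH^*(W)$ to the graded center of $QH(L;A)$, natural in $A$. On the image of $H^*(W)$ it counts pearly trajectories whose first disc, possibly constant, has an interior marked point on a dual cycle \cite{BC09,BC12,Zapolsky,RS}.

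\item[(F4)] Let $A = \C$, and suppose that the weighted sum of the boundaries of the Maslov index two discs through a generic point of the torus $L$ vanishes in $H_1(L;\C)$. Then the pearl complex of a perfect Morse function has zero differential, and $QH(L;\C)$ is a Clifford algebra on three generators, possibly degenerate \cite{Cho,BC12}.

\item[(F5)] Let $g_\tau$ be a circle action on $W$ preserving $\theta$, and let $\tilde g$ be a lift of the map $\gamma(\tau) \mapsto g_\tau \gamma(\tau)$ to capped loops. Floer data transported by $g$ are admissible for computing $SH^*(W)$, and transport defines an automorphism $\tilde g_*$ of $SH^*(W)$ as an $R$-module. It has degree zero if $g$ preserves a trivialization of the canonical bundle. This is the construction of \cite{Seidel97}; the required maximum principle is proved in \cite{Ritter16,MU}.
\end{enumerate}

The homology classes computed in Section \ref{sec:discs} involve only discs of minimal Maslov index. They are therefore unchanged when the complex structure is replaced by a generic almost complex structure which is convex at infinity.

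We begin with the two counts described in the introduction. Let $I$ be the number of interior lattice points of $P$.

\begin{lemma} \label{lem:upper}
$\dim_K SH^3(W) \otimes_R K \leq I + q - 1$.
\end{lemma}

\begin{proof}
By (F2) and Lemma \ref{lem:homology}, it suffices to find a nondegenerate contact form on the link for which all indices are even and at most $I$ orbits have index zero. This is contained in \cite{AM,AMM}, and we recall the argument.

Take the toric Reeb flow of a generic vector $\xi$ in the interior of the cone over $P \times \{1\}$. It has one simple closed orbit for each edge $[p,p']$ of $P \times \{1\}$. Extend $p,p'$ to a basis $p,p',\eta$ of $N \oplus \Z$ with $\eta$ of height zero, such that $\xi$ is a positive multiple of $\alpha p + \alpha' p' + \eta$. The numbers $\alpha, \alpha'$ are irrational. In the corresponding chart $\C^2 \times \C^\times$ the orbit lies in $0 \times \C^\times$, and the holomorphic volume form is $dx \wedge dx' \wedge d\log y$. Along the $k$-th iterate the flow rotates $x$ and $x'$ by $2\pi k\alpha$ and $2\pi k\alpha'$. This iterate is therefore nondegenerate, with
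$$ \CZ = 2\lfloor k\alpha \rfloor + 2\lfloor k\alpha' \rfloor + 2 = 2(\operatorname{ht}(n) - 1), $$
where $\operatorname{ht}(n)$ is the height of the lattice point
$$ n = \lceil k\alpha \rceil p + \lceil k\alpha' \rceil p' + k\eta. $$
The point $n$ lies in the interior of the cone spanned by $\xi, p, p'$, so it determines the edge and then $k$. Thus the orbits of index zero inject into the interior lattice points of $P$.
\end{proof}

Let $\check T_i = \Spec \C[N_i]$ and $Z_i = \{f_i = 0\} \subset \check T_i$. Then $Z_i$ is a point if $R_i$ is a segment, and a thrice-punctured sphere if $R_i$ is a triangle. The irreducible components of $S$ are
\begin{equation} \label{eq:components}
S_{ij} = Z_i \times Z_j \times \prod_{k \neq i,j} \check T_k.
\end{equation}
Let $K_{ij}$ be the function field of $S_{ij}$.

\begin{lemma} \label{lem:degree}
$\cO(S)$ embeds in $\cO(S) \otimes_R K = \prod_{i<j} K_{ij}$, and this algebra has dimension $I + q - 1$ over $K$.
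\end{lemma}

\begin{proof}
The fibers of $\Spec \C[\Lambda] \to \Spec R$ are translates of $\Spec \C[N]$. On a general fiber, $f_i$ and $f_j$ are, up to scale, general Laurent polynomials with Newton polytopes $R_i$ and $R_j$. By Bernstein's theorem \cite{Bernstein}, $S_{ij} \to \Spec R$ is generically finite of degree
$$ [K_{ij}:K] = \Area(R_i + R_j) - \Area(R_i) - \Area(R_j) > 0. $$
This proves the first assertion. By bilinearity of mixed area, the sum of these degrees is $\Area(P) - b/2$. By Pick's formula this equals $I + m/2 - 1 - b/2 = I + q - 1$.
\end{proof}

Next we produce functions on $S$ from $SH^0(W)$. Take $A = \cO(S)$, with $w^{\beta_0} = 1$ as before, and fix a perfect Morse function on $L$. By \eqref{eq:gradient} and (F4), the pearl differential vanishes at every point of $S$. It therefore vanishes over the reduced ring $A$. So $QH(L;A)$ is free of rank eight, and its formation commutes with base change.

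\begin{prop} \label{prop:character}
There is a surjective $R$-algebra homomorphism $\chi: SH^0(W) \to \cO(S)$ such that $\CO(s) - \chi(s)$ is nilpotent in $QH(L;\cO(S))$ for every $s$.
\end{prop}

\begin{proof}
Let $\chi(s)$ be one eighth of the trace of multiplication by $\CO(s)$. In a complex Clifford algebra, the radical of the quadratic form generates a nilpotent ideal, and the even central elements of the quotient are scalars. So at each point of $S$ the element $\CO(s)$ is a scalar plus a nilpotent, and the scalar is the value of $\chi(s)$. Since $S$ is reduced, it follows that $(\CO(s) - \chi(s))^8 = 0$ and that $\chi$ is a homomorphism.

For surjectivity we use the formula for the closed-open image of a Seidel element, which for closed manifolds is due to Charette--Cornea \cite{CC}; see also \cite{Tonkonog}. Let $e \in \Lambda$, and let $g_\tau$ be the circle action defined by $\pi(e)$. Choose the lift $\tilde g$ which sends the constant loop at a point of $O$ to its orbit capped by a disc of class $e$. Since $T$ preserves $\Omega$, the element $s_e = \tilde g_*(1)$ has degree zero.

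The lift $\tilde g$ sends a loop in $L$ with a cap of class $\beta \in H_2(W,L)$ to a loop in $L$ with a cap of class $\beta + e$. Indeed, the new class differs from $\beta + e$ by the annulus swept out by a path with endpoints on $L$. Such a path is homotopic into $L$, since $W$ is simply connected.

Now $g$ preserves $L$ and its framing, and its Hamiltonian vanishes on $L$. So $v(\sigma,\tau) \mapsto g_\tau v(\sigma,\tau)$ is an orientation-preserving bijection from the half-cylinders defining $\CO$ to those for the transported Floer data. It does not move the boundary marked point at $\tau = 0$, and it adds $e$ to the class of the capped half-cylinder. Hence $\CO \circ \tilde g_* = w^{e}\, \CO$, up to replacing $e$ by $-e$ according to the convention for weights. Evaluating at $1$ shows that every monomial lies in the image of $\chi$.
\end{proof}

\begin{thm} \label{thm:algebra}
Let $M = SH^3(W) \otimes_R K$. Then $M \cong \prod_{i<j} K_{ij}$, with $SH^0(W)$ acting through $\chi$. Consequently $\chi$ induces an isomorphism of $R$-algebras
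$$ SH^0(W) / \operatorname{Ann}(M) \cong \cO(S). $$
\end{thm}

\begin{proof}
Let $y_i \in SH^3(W)$ be the image of the class dual to the cycle $\Gamma_i$ of Proposition \ref{prop:sweep}. We compute $\CO(y_i)$ by (F3). A trajectory of total Maslov index $2k$ contributes to the Morse complex of $L$ in homological degree $2k$, so $k \leq 1$. Its first disc is non-constant, because $\Gamma_i$ misses $L$. So it consists of a single disc of Maslov index two, and $\CO(y_i) = \pm\Theta(\Gamma_i)$. As the pearl differential vanishes, Proposition \ref{prop:sweep} shows that
$$ \CO : M \to QH(L;K_{ij}) $$
is nonzero for all $i < j$.

Put $B = SH^0(W) \otimes_R K$. By Proposition \ref{prop:character} and Lemma \ref{lem:degree}, $B$ surjects onto $\prod_{i<j} K_{ij}$. The kernels $\mathfrak m_{ij}$ of the maps $B \to K_{ij}$ are thus distinct maximal ideals. The ideal $\mathfrak m_{ij}$ acts by commuting nilpotent operators on $QH(L;K_{ij})$, which is finite-dimensional over $K$. Since $M$ has nonzero image there, $M/\mathfrak m_{ij} M \neq 0$.

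By the Chinese remainder theorem, the map
$$ M \to \bigoplus_{i<j} M/\mathfrak m_{ij} M $$
is surjective. Each summand is a nonzero vector space over $K_{ij}$, so the target has dimension at least $I + q - 1$ by Lemma \ref{lem:degree}. By Lemma \ref{lem:upper} the map is an isomorphism, and each summand is one-dimensional over $K_{ij}$. Since $\cO(S)$ embeds in $\prod K_{ij}$, the annihilator of $M$ in $SH^0(W)$ is $\ker\chi$.
\end{proof}

\section{Recovering the decomposition} \label{sec:torelli}

As an abstract variety, $S$ depends only on $a$ and $b$. The decomposition is encoded in the map $S \to \Spec R$, and we read it off from the units.

\begin{lemma} \label{lem:units}
Suppose that $q \geq 3$, or that $\cD$ consists of two triangles. Then $e \mapsto w^e$ is an isomorphism $\Lambda \to \cO(S)^\times/\C^\times$.
\end{lemma}

\begin{proof}
The units on each factor of \eqref{eq:components} are constant multiples of monomials. Hence a unit on $S$ restricts on $S_{ij}$ to a constant times some $w^e$. The component $e_k \in N_k$ is uniquely determined, unless $R_k$ is a segment and $k \in \{i,j\}$. If $e_k$ is determined on two components of $S$, then it is also determined on their intersection, so the two values agree. Under our hypothesis every $e_k$ is determined on some component. We obtain a unique $e \in \Lambda$ such that the unit divided by $w^e$ is constant on every component. Any two components meet, so it is constant on $S$.
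\end{proof}

\begin{thm}[Symplectic Torelli theorem] \label{thm:torelli}
Let $W = W_\cD$ and $W' = W_{\cD'}$ be simply connected. Then $\widehat W$ and $\widehat W'$ are symplectomorphic if and only if $\cD$ and $\cD'$ are equivalent. Moreover, for every symplectomorphism $\Phi: \widehat W \to \widehat W'$, the map $\Phi_*: H \to H'$ is induced by an equivalence of decompositions.
\end{thm}

\begin{proof}
An equivalence identifies the two families of Section \ref{sec:fibers}, and hence the completed Milnor fibers.

Conversely, let $\Phi$ be a symplectomorphism. It is exact since $H^1(W;\R) = 0$. The Betti numbers give $(a,b) = (a',b')$. By (F1) and Theorem \ref{thm:algebra} we obtain an isomorphism of $\C$-algebras
$$ \Psi: \cO(S) \to \cO(S'), \qquad \Psi(w^h) = w^{\Phi_* h} \quad \text{for } h \in H. $$

Suppose first that Lemma \ref{lem:units} applies. Then $\Psi(w^e) = \kappa(e)\, w^{\tilde\alpha(e)}$ for an isomorphism $\tilde\alpha: \Lambda \to \Lambda'$ extending $\Phi_*$ and a character $\kappa$ of $\Lambda$. So $\Psi$ is induced by an isomorphism of the ambient tori composed with a translation. We claim that, after reordering, $\tilde\alpha(N_i) = N_i'$ for all $i$.

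Let $q \geq 3$. No nontrivial translation of $\check T_i$ preserves $Z_i$. By \eqref{eq:components}, the characters which are trivial on the stabilizer of $S_{ij}$ therefore form the lattice $N_i \oplus N_j$. So $\tilde\alpha$ matches the lattices $N_i \oplus N_j$ with the lattices $N_k' \oplus N_l'$. The nonzero intersections of two distinct lattices $N_i \oplus N_j$ are exactly the $N_i$, and the claim follows. After this reordering, $S_{ij}$ corresponds to $S'_{ij}$.

Let $\cD$ consist of two triangles, so that $S = Z_1 \times Z_2$. A non-constant unit on $Z_i$ omits only finitely many values. So if $e_1$ and $e_2$ are both nonzero, then $w^{(e_1,e_2)}: S \to \C^\times$ is surjective, and likewise for $S'$. On the other hand, each of $w_{i1}$, $w_{i2}$ and $w_{i1}/w_{i2}$ omits the value $-1$. Hence $\tilde\alpha$ sends the three elements $u_{i1}$, $u_{i2}$ and $u_{i1} - u_{i2}$ of $N_i$ into $N_1' \cup N_2'$. Their images must lie in the same summand, which proves the claim.

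In both cases, projection to the $i$-th factor shows that $Z_i$ corresponds to $Z_i'$. So $f_i$ is carried to $f_i'$ times a unit of $\C[N_i']$. Taking Newton polytopes, $\tilde\alpha$ carries $R_i \subset (N_i)_\R$ to a translate of $R_i'$. Since $\tilde\alpha(H) = H'$, it descends to an isomorphism $\alpha$ from $N = \Lambda/H$ to $N' = \Lambda'/H'$. This is an equivalence inducing $\Phi_*$.

Two cases remain. If $\cD$ consists of two segments, they form a basis of $N$. The same holds for $\cD'$, and $H = 0$, so there is nothing more to prove.

Finally let $R_1, R_1'$ be segments and $R_2, R_2'$ triangles. Then $S \cong Z_2$ and $\cO(S)^\times/\C^\times = N_2 = N$. As above, $\Psi$ induces an isomorphism $\alpha: N \to N'$ carrying $R_2$ to a translate of $R_2'$. Here $H = \{(-u,u) : u \in N_1\}$, and $w^{(-u,u)}$ has class $u$ in $\cO(S)^\times/\C^\times$. Hence $\alpha(N_1) = N_1'$, and $\alpha$ is an equivalence inducing $\Phi_*$.
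\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:cor}(1)]
The edges of $P$ determine a decomposition into segments, if there is one. So if $P$ has two different decompositions, one of them contains a unimodular triangle. Then the edge vectors of $P$ generate $N$, and all Milnor fibers of $X_P$ are simply connected. Theorem \ref{thm:torelli} applies, and an equivalence between two decompositions of $P$ carries $P$ to a translate of itself.
\end{proof}

\section{Examples} \label{sec:examples}

We write $[u]$ for the segment from $0$ to $u$. If $\Delta$ is a unimodular triangle with edge vectors $u, u', u''$, then up to translation
\begin{equation} \label{eq:hexagon}
\Delta + (-\Delta) = [u] + [u'] + [u''].
\end{equation}

\subsection{The hexagon}
The two sides of \eqref{eq:hexagon} give the two smoothings of the cone over the del Pezzo surface of degree six. Their Betti numbers $(b_2,b_3)$ are $(2,1)$ and $(1,2)$, so topology already distinguishes them. For two triangles, $S$ is a product of two thrice-punctured spheres and has degree two over $\Spec R$. For three segments, $S$ consists of three copies of $\C^\times$ through a common point, each of degree one.

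\subsection{A decagon}
Let $u = (0,1)$ and $u_j = (1,j)$, and put
$$ P = [u] + [u_0] + [u_1] + [u_2] + [u_3]. $$
With $\Delta_j = \conv\{0, u_j, u_{j+1}\}$, relation \eqref{eq:hexagon} gives two decompositions
$$ \cD = (\Delta_0, -\Delta_0, [u_2], [u_3]), \qquad \cD' = (\Delta_1, -\Delta_1, [u_0], [u_3]). $$
Both Milnor fibers are diffeomorphic to the boundary connected sum of four copies of $S^2 \times D^4$ and three copies of $S^3 \times D^3$. Here $I = 10$, so in both cases $SH^3$ has rank $13$. The simple summands of the module $M$ have dimensions
$$ 1,2,2,2,3,3 \quad \text{for } \cD, \qquad\qquad 2,2,2,2,2,3 \quad \text{for } \cD' $$
over $K$. These numbers already show that the completions are not symplectomorphic.

\subsection{Arbitrarily many Milnor fibers}
For $j = 1, \ldots, 2k$, now let
$$ \Delta_j = \conv\{(0,0), (1,2j), (2,4j+1)\}. $$
These triangles are unimodular. Their edges have slopes $2j$, $2j + \frac12$ and $2j+1$, which are all distinct. So $P = \sum_j (\Delta_j + (-\Delta_j))$ has $12k$ edges, all of length one.

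Given a $k$-element subset $J \subset \{1, \ldots, 2k\}$, decompose the $j$-th hexagon into two triangles if $j \in J$, and into three segments otherwise. This gives $\binom{2k}{k}$ different decompositions, all with $a = 3k$ and $b = 2k$. By Theorem \ref{thm:smooth} their Milnor fibers are diffeomorphic, with homotopic almost complex structures.

The affine automorphism group of $P$ is isomorphic to a finite subgroup of $GL_2(\Z)$, so it has order at most $12$. By Theorem \ref{thm:torelli}, the completions fall into at least $\frac{1}{12}\binom{2k}{k}$ symplectomorphism classes. This proves Corollary \ref{intro:cor}(2).

\end{document}
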